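\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\B}{\{0,1\}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\Ext}{\mathsf{Ext}}
\newcommand{\inn}{\mathrm{in}}

\title{Explicit Dispersers approaching Capacity using Partitions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct explicit dispersers that output almost all the entropy of their source and have optimal degree, including the leading constant. A disperser for $n$-bit sources of entropy $k=n-\Delta$ that hits every set of density $\eps$ needs degree about $D^*=\Delta/\log_2\frac{1}{1-\eps}$. For all fixed $\eps,\gamma\in(0,1)$ we obtain \emph{explicit} dispersers with
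\begin{itemize}
\item degree $(1+\gamma)D^*$ and output length $k-\widetilde O(\sqrt\Delta)$, and
\item degree $(1+\gamma)cD^*$ and output length $k-\widetilde O(\Delta^{1/(c+1)})$, for every fixed integer $c\ge1$.
\end{itemize}
In particular, linear degree and output length $(1-o(1))k$ can be had together for every $k\ge n^{\Omega(1)}$. Linear degree with $\Omega(k)$ output bits was previously known for $k=\Omega(n)$ [Zuckerman, 2007].

The proof resembles the local-to-global analysis that Jeronimo, Mittal, Srivastava, and Tulsiani [STOC'25] introduced for list decoding. We partition the list of bad inputs by their local projections, and bound each part using a small inner disperser and a test chosen for that part.

As a corollary, a one-sided error algorithm with $m$ random bits and error $1/2$ can be amplified to error $2^{-t}$ with $(1+\gamma)t$ runs and $m+t+\widetilde O(\sqrt t)$ random bits.
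\end{abstract}

\section{Introduction}

A disperser is an unbalanced bipartite graph in which every large set of left vertices is adjacent to most of the right side. We write it as a function $\Gamma:\B^n\times[D]\to\B^m$. It is a \emph{$(k,\eps)$-disperser} if, for every $T\subseteq\B^m$ of density at least $\eps$, the list
\[
\calL(\Gamma,T)~=~\{x\in\B^n ~\mid~ \Gamma(x,y)\notin T \text{ for all } y\in[D]\}
\]
has fewer than $2^k$ elements. Its two main costs are the \emph{degree} $D$ and the \emph{entropy loss} $k-m$. Think of $T$ as the set of witnesses of a randomized algorithm with $m$ coins. Then $\Gamma$ finds a witness with $D$ runs and $n$ coins, and fails with probability less than $2^{-\Delta}$, where $\Delta=n-k$ is the \emph{deficiency}.

\paragraph{The capacity of dispersers.}
Let $\chi(\eps)=\log\frac1{1-\eps}$, with all logarithms in base $2$. One independent sample reduces the failure probability by a factor $2^{\chi(\eps)}$, and on a large domain no sampling scheme does noticeably better. Thus $D$ is at least roughly
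\[
D^*~=~\Delta/\chi(\eps).
\]
A random function essentially attains this degree, with entropy loss $\log D$ (Claim~\ref{clm:capacity}, see also \cite{RT00,Gol11}). In analogy with codes, we say that dispersers of degree $(1+\gamma)D^*$, for arbitrarily small $\gamma$, \emph{approach capacity}. For $\eps=1/2$ this means that each run halves the error, as an independent run would, while consuming only about one new random bit.

\paragraph{Explicit constructions.}
The problem of matching random dispersers explicitly goes back to Sipser~\cite{Sip88}, who asked for degree $O(n)$ with $k=m=\sqrt n$. Saks, Srinivasan, and Zhou~\cite{SSZ98} obtained polynomial degree for $k=n^{\Omega(1)}$. Ta-Shma~\cite{Ta02} and Ta-Shma, Umans, and Zuckerman~\cite{TUZ07} brought the entropy loss down to $O(\log n)$, still with polynomial degree. See \cite{Sha11} for a survey of these objects and of the closely related extractors.

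Reducing the degree to linear has been harder. The extractors of \cite{TZS06,SU05} have nearly linear degree when they output $k^{\theta}$ bits, for suitable constants $\theta<1$. Zuckerman~\cite{Zuc07} achieved degree $O(n)$ and $m=(1-\alpha)k$ for $k=\delta n$, where the hidden constant depends on the constants $\alpha$ and $\delta$. For $\delta=o(1)$, his dispersers lose a factor $\mathrm{poly}(1/\delta)$ in both the degree and the output length. Recent samplers~\cite{XZ25,CW26} nearly optimize the dependence on $\eps$ in the two-sided setting, with an entropy loss proportional to $\Delta$. To our knowledge, no published construction has degree $O(n)$ and output length $\Omega(k)$ when $k=n^{1-\Omega(1)}$.

\paragraph{Error reduction.}
The leading constant of $D^*$ can be approached by random walks on expanders~\cite{AKS87,CW89,IZ89}. For $\eps=1/2$, reaching degree $(1+\gamma)D^*$ in this way takes $\Theta(\log(1/\gamma))$ random bits per step. The entropy loss is then a large multiple of $\Delta$, which forces $k/n$ to be close to $1$. We know of no earlier construction that approaches capacity even for $k=n/2$ and $m=n/4$.

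\subsection{The prefix construction and our results}

Our main result gives linear degree for every polynomial entropy, and approaches capacity once $k$ is somewhat larger than $\sqrt\Delta$.

\begin{theorem}[Informal version of Theorems~\ref{thm:const} and~\ref{thm:small-eps}]\label{thm:intro}
Fix $\gamma>0$ and an integer $c\ge1$. For all $\eps\in(0,1/2]$ and all $n,k$ with $\Delta=n-k$ sufficiently large, there is an \emph{explicit} $(k,\eps)$-disperser with
\[
D~\le~(1+\gamma)\cdot c\cdot\frac{\Delta}{\chi(\eps)}
\qquad\text{and}\qquad
m~\ge~k-\Delta^{1/(c+1)}\log^6\Delta-O(\log(1/\eps)).
\]
\end{theorem}

For $k\ge n^\alpha$ and constant $\eps$, the choice $c=\lfloor1/\alpha\rfloor$ gives degree $O(n)$ and $m=(1-o(1))k$. This includes Sipser's parameters, up to a factor $1+o(1)$ in $k$. The choice $c=1$ and $\eps=1/2$ gives the following.

\begin{corollary}
Fix $\gamma>0$. For all sufficiently large $t$ and all $m$, an algorithm with $m$ random bits and one-sided error $1/2$ can be amplified to error $2^{-t}$ using $(1+\gamma)t$ runs, $m+t+O(\sqrt t\log^6t)$ random bits, and $\mathrm{poly}(m,t)$ additional time.
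\end{corollary}

When $2^m\gg t$, any disperser of degree $O(t)$ for this task needs $(1-o(1))t$ runs and $m+t-O(\log t)$ random bits. The first bound is Claim~\ref{clm:capacity}. The second holds because $2^k$ left vertices have at most $2^kD$ neighbors.

\paragraph{The prefix construction.}
We describe the case $c=1$ and $n=\tau^2$. Cut the input $x$ into $\tau$ blocks of $\tau$ bits. For a block $I$, let $x_I$ be its content and let $x_{<I}$ be the part of $x$ preceding it. The ingredients are an \emph{inner disperser} $\Gamma_\inn$ on $\tau$ bits, with small degree but short output, and an extractor $\Ext$, with long output but possibly very large degree. We set
\[
\Gamma(x,(I,y))~=~\Ext\big(x_{<I},\,\Gamma_\inn(x_I,y)\big).
\]
The degree of $\Gamma$ per input bit equals that of $\Gamma_\inn$. The degree of $\Ext$ does not enter.

\paragraph{Local-to-global results for dispersers.}
Jeronimo, Mittal, Srivastava, and Tulsiani~\cite{JMST25} proved that the construction of Alon, Edmonds, and Luby~\cite{AEL95} lifts optimal list decodability from a small inner code to a long code. Their method has since been extended to other properties of short lists of codewords~\cite{GGH26,CWZZ26}. We prove a statement of the same kind for dispersers, whose lists have exponential size.

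\begin{theorem}[Special case of Theorem~\ref{thm:ltg}]\label{thm:ltg-intro}
If $\Gamma_\inn$ is a $(\kappa,\eps-\eta)$-disperser and $\Ext$ is a $(k_0,\eta)$-extractor, then $\Gamma$ is a $(k,\eps)$-disperser with $k=k_0+\tau+\tau\kappa+\log(D+1)$.
\end{theorem}

\paragraph{Remarks.}
\begin{itemize}
\item[-] Our dispersers work even when each seed $y$ has its own test set $T_y$. They are therefore codes that can be list recovered, without errors, from input lists of size $(1-\eps)2^m$. We claim no decoding algorithm.
\item[-] For constant $\eps$ we approach capacity for all $k\ge\log^3n$, but for small $k$ the output length is only $\Omega(k/\log n)$ (Corollary~\ref{cor:low}). We do not obtain linear degree together with $m=\Omega(k)$ when $k=n^{o(1)}$.
\item[-] The entropy loss is $o(\Delta)$, but it is much larger than the $\log D$ of a random function.
\item[-] The analysis is one-sided and does not show that $\Gamma$ is an extractor.
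\end{itemize}

\subsection{An overview of proofs and techniques}

We sketch Theorem~\ref{thm:ltg-intro}. Fix a test $T$ and let $\calL$ be its list.

\paragraph{Sampling bound.}
A string $p$ turns $T$ into a \emph{local test} $T^p=\{z\mid\Ext(p,z)\in T\}$ on the outputs of $\Gamma_\inn$. Since extractors are samplers, $T^p$ has density at least $\eps-\eta$ for all but $2^{k_0}$ strings $p$. For such $p$, fewer than $2^\kappa$ blocks miss $T^p$ under $\Gamma_\inn$.

\paragraph{A wrong proof.}
It is tempting to feed all of $x$ to the extractor. Apart from $2^{k_0}$ exceptions, every $x\in\calL$ would then have each of its $\tau$ blocks in an inner list of size $2^\kappa$, suggesting $|\calL|\le2^{k_0}+2^{\tau\kappa}$. But the inner list is determined by $T^x$, which changes with $x$. The inner disperser only limits sets of inputs that share a local test.

\paragraph{Partitions and erasures.}
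The key step in \cite{JMST25} is to partition a list by local projections, and to treat each part with a center chosen for that part. Our argument is similar, with tests in place of centers. Inputs that agree before a block $I$ share the local test $T^{x_{<I}}$. If this test is dense, their projections to $I$ split them into fewer than $2^\kappa$ parts. Each part agrees on a longer prefix, so it has a common test at the next block. If the test is sparse, we learn nothing about the block and regard it as \emph{erased}.

\paragraph{Induction.}
An input may have many erased blocks, but only the last one matters. The prefix before it is an exception to the sampling bound, so it has about $2^{k_0}$ possible values, however many earlier erasures it contains. The erased block itself has $2^\tau$ possible values. Induction on the partitions then leaves $2^{\tau\kappa}$ possibilities for the rest.

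For $c>1$ we use blocks of $c$ different lengths. The erasure then costs one of the shortest blocks, and the rest of the input is covered by few blocks.

\paragraph{Inner dispersers.}
It remains to find an inner disperser that approaches capacity with polylogarithmic entropy and output length. An outer code of rate close to $1$ reduces its input length to polylogarithmic. Theorem~\ref{thm:ltg-intro} then reduces the problem to a much smaller copy of itself. After three rounds, exhaustive search is affordable. Each round changes the degree by a factor arbitrarily close to $1$.

\paragraph{Discussion.}
From \cite{JMST25} we take the local-to-global viewpoint, and our induction over partitions resembles theirs. We do not need the redistribution of symbols along an expander, so our setting is closest to their treatment of interleaved codes, which builds on \cite{GGR11}. Using a later block to seed an extractor for an earlier one is block-source extraction~\cite{CG88,NZ96}, and trying many cut points is central to \cite{SSZ98,Ta02}. Our outer code is due to Guruswami and Rudra~\cite{GR08}. What is new is the accounting. Each cut point is charged only for the length of its own block, and the list is counted directly, so no constant factor is lost.

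\section{Preliminaries}

\subsection{Dispersers}

A family of functions is \emph{explicit} if it can be evaluated deterministically in time $\mathrm{poly}(n)$, where the polynomial may depend on parameters that were declared fixed. We write $\mu(T)$ for the density of a set. From now on we use the following slightly stronger definition.

\begin{definition}[Dispersers]
Let $\Gamma:\B^n\times[D]\to\B^m$. An \emph{$\eps$-test} is a tuple $T=(T_y)_{y\in[D]}$ of subsets of $\B^m$, each of density at least $\eps$. Its \emph{list} is
\[
\calL(\Gamma,T)~=~\{x\mid\Gamma(x,y)\notin T_y\text{ for all }y\in[D]\}.
\]
We call $\Gamma$ a \emph{$(k,\eps)$-disperser} if $|\calL(\Gamma,T)|<2^k$ for every $\eps$-test $T$.
\end{definition}

This property is preserved by dropping output bits, and by restricting to shorter inputs padded with zeros. The following bounds are standard.

\begin{claim}[Capacity]\label{clm:capacity}
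Let $k\le n$ be positive integers, $\Delta=n-k$ and $M=2^m$.
\begin{enumerate}
\item Suppose $\eps'=\lceil\eps M\rceil/(M-D)$ lies in $(0,1)$. Then every $(k,\eps)$-disperser has $D>\Delta/\chi(\eps')$, even if only tests with all $T_y$ equal are considered.
\item If $D\ge(\Delta+3)/\chi(\eps)$ and $k\ge m+\log D$, then a $(k,\eps)$-disperser exists.
\end{enumerate}
\end{claim}

\begin{proof}
A random set of size $\lceil\eps M\rceil$ avoids all neighbors of a given input with probability at least $\prod_{0\le i<D}\big(1-\frac{\lceil\eps M\rceil}{M-i}\big)\ge(1-\eps')^D$. So some list has size at least $2^n(1-\eps')^D$, which gives the first part.

For the second part, choose $\Gamma$ at random and put $K=2^k$. For a fixed test, the inputs lie in the list independently, each with probability at most $2^{-\Delta-3}$. The list has at least $K$ elements with probability at most $(e2^n/K)^K2^{-(\Delta+3)K}<2^{-K}$. There are at most $2^{DM}\le2^K$ tests.
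\end{proof}

Note that $\eps'=(1+o(1))\eps$ when $M\gg D+1/\eps$.

\subsection{Expanders and extractors}

Powers of the Margulis--Gabber--Galil graph give the following (\cite{GG81}, see \cite[Section 8]{HLW06}). Norms are taken under the uniform distribution.

\begin{theorem}\label{thm:expander}
For every even $n$ and $\lambda\in(0,1/2]$ there are explicit permutations $\pi_w$ of $\B^n$, indexed by $w\in\B^{d_0}$ with $d_0=O(\log(1/\lambda))$, such that the operator $(Pf)(a)=\E_w f(\pi_w(a))$ is symmetric and satisfies $\|Pf-\E f\|_2\le\lambda\|f\|_2$ for all $f$.
\end{theorem}

A function $\Ext:\B^n\times\B^d\to\B^m$ is a \emph{$(k,\eta)$-extractor} if $\Ext(X,Z)$ is within statistical distance $\eta$ of uniform whenever $X$ has min-entropy at least $k$ and $Z$ is uniform and independent of $X$.

\begin{theorem}[{\cite[Section 5]{GUV09}}]\label{thm:guv}
For every fixed $\eta>0$ and all $k\le n$, there is an explicit $(k,\eta)$-extractor with seed length $O_\eta(\log^2n)$ and output length $k-O_\eta(1)$.
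\end{theorem}

We need a version whose seed length depends only on the deficiency. It is due to \cite{GW97,RVW00}, and we derive the exact form below in Appendix~\ref{app}.

\begin{lemma}\label{lem:ext}
For every fixed $\eta\in(0,1)$ there is an integer $A_\eta$ with the following property. Let $m\ge1$, $W\ge2$ and $k_0=m+A_\eta$. If $k_0\le n\le k_0+W$ and $d\ge A_\eta\log^2W$, then there is an explicit $(k_0,\eta)$-extractor $\B^n\times\B^d\to\B^m$.
\end{lemma}

\section{A local-to-global theorem for dispersers}

Fix integers $\tau\ge2$, $c\ge1$ and $n_0\ge0$, and put $W=\tau^{c+1}$ and $n=n_0+W$. For each $j\in[c]$, cut the last $W$ positions into consecutive intervals of length $\tau^j$. These are the \emph{blocks of level $j$}. If $t+1$ is the first position of a block $I$, we call $t$ its \emph{start}. For $x\in\B^n$, let $x_I$ be the restriction of $x$ to $I$. Let $x_{<I}\in\B^n$ be $x$ with all positions after $t$ set to zero.

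\begin{definition}[Prefix construction]
Given $\Ext:\B^n\times\B^d\to\B^m$ and inner functions $\Gamma_j:\B^{\tau^j}\times[D_j]\to\B^d$ for $j\in[c]$, define
\[
\Gamma(x,(I,y))~=~\Ext\big(x_{<I},\,\Gamma_j(x_I,y)\big),
\]
where $I$ is any block, $j$ is its level, and $y\in[D_j]$. The degree of $\Gamma$ is $D=\sum_{j}D_j\cdot W/\tau^j$.
\end{definition}

\begin{theorem}\label{thm:ltg}
Let $0<\eta<\eps$ and $\kappa\ge0$. Suppose each $\Gamma_j$ is a $(\kappa,\eps-\eta)$-disperser, and $\Ext$ is a $(k_0,\eta)$-extractor with $k_0\ge n_0$. Then $\Gamma$ is a $(k,\eps)$-disperser for
\[
k~=~k_0+\tau+c\tau\kappa+\log(D+1).
\]
\end{theorem}

For the rest of this section, fix an $\eps$-test $T=(T_{(I,y)})$ and write $\calL=\calL(\Gamma,T)$.

\paragraph{Local tests and induced partitions.}
For a block $I$ of level $j$ and a string $p\in\B^n$, define the local test $T^{I,p}=(T^{I,p}_y)_{y\in[D_j]}$ by
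\[
T^{I,p}_y~=~\{z\in\B^d\mid\Ext(p,z)\in T_{(I,y)}\}.
\]
The pair $(I,p)$ is \emph{erased} if $\mu(T^{I,p}_y)<\eps-\eta$ for some $y$. We say that $I$ is \emph{erased for $x$} if $(I,x_{<I})$ is erased. The next claim is the usual sampling property of extractors~\cite{Zuc97}.

\begin{claim}[Sampling bound for erasures]\label{clm:sampling}
There are fewer than $D\cdot2^{k_0}$ erased pairs.
\end{claim}

\begin{proof}
Fix $(I,y)$ and let $S$ be the set of strings $p$ with $\mu(T^{I,p}_y)<\eps-\eta$. If $|S|\ge2^{k_0}$, then the uniform distribution on $S$ has min-entropy at least $k_0$. On this source, $\Ext$ lands in $T_{(I,y)}$ with probability less than $\mu(T_{(I,y)})-\eta$, a contradiction. Now sum over the $D$ choices of $(I,y)$.
\end{proof}

A block $I$ \emph{induces a partition} of any set $\calH\subseteq\calL$, in which $x$ and $x'$ share a part exactly when $x_I=x'_I$.

\begin{claim}[Local bound]\label{clm:local}
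Let $\calH\subseteq\calL$ satisfy $x_{<I}=p$ for all $x\in\calH$, where $(I,p)$ is not erased. Then $I$ partitions $\calH$ into fewer than $2^\kappa$ parts.
\end{claim}

\begin{proof}
Let $j$ be the level of $I$. For $x\in\calH$ and every $y$ we have $\Ext(p,\Gamma_j(x_I,y))\notin T_{(I,y)}$. Hence $x_I\in\calL(\Gamma_j,T^{I,p})$. This list has fewer than $2^\kappa$ elements, since $T^{I,p}$ is an $(\eps-\eta)$-test.
\end{proof}

\paragraph{Completing the induction.}
We now apply the local bound repeatedly, with a different test for each part.

\begin{lemma}[Inductive bound on lists]\label{lem:induct}
Let the blocks $I_1,\dots,I_\nu$, from left to right, partition the positions $t+1,\dots,n$. Let $\calH\subseteq\calL$ consist of inputs that agree on the first $t$ positions, and suppose that no $I_i$ is erased for any $x\in\calH$. Then $|\calH|\le2^{\kappa\nu}$.
\end{lemma}

\begin{proof}
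We use induction on $\nu$. If $\nu=0$, then $t=n$ and $|\calH|\le1$. Otherwise, assume $\calH$ is nonempty. All its members have the same $x_{<I_1}$, so by Claim~\ref{clm:local} the block $I_1$ partitions $\calH$ into fewer than $2^\kappa$ parts. The members of one part agree on the first $t+|I_1|$ positions. By the induction hypothesis for $I_2,\dots,I_\nu$, each part has size at most $2^{\kappa(\nu-1)}$.
\end{proof}

\begin{claim}\label{clm:tile}
If $n_0\le t\le n$ and $\tau$ divides $t-n_0$, then the positions $t+1,\dots,n$ can be partitioned into at most $c\tau$ blocks.
\end{claim}

\begin{proof}
Write $n-t=\sum_{j=1}^ca_j\tau^j$ with $0\le a_j\le\tau$. Starting at the right end, take $a_c$ intervals of length $\tau^c$, then $a_{c-1}$ intervals of length $\tau^{c-1}$, and so on. Each interval of length $\tau^j$ ends at a distance from $n$ that is divisible by $\tau^j$, so it is a block.
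\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ltg}]
We split $\calL$ into classes, each of size at most $2^{c\tau\kappa}$.

First take the inputs with no erased block, and classify them by their first $n_0$ bits. This gives at most $2^{n_0}\le2^{k_0}$ classes. Lemma~\ref{lem:induct} and Claim~\ref{clm:tile}, with $t=n_0$, bound the size of each.

For every other $x\in\calL$, choose a block $I$ that is erased for $x$ and has the largest possible start $t_0$. Classify $x$ by the erased pair $(I,x_{<I})$ together with its $\tau$ bits in positions $t_0+1,\dots,t_0+\tau$. By Claim~\ref{clm:sampling} there are fewer than $D\cdot2^{k_0+\tau}$ such classes. The members of a class agree on the first $t=t_0+\tau$ positions. Every block within positions $t+1,\dots,n$ has start larger than $t_0$, so it is not erased for any member. Lemma~\ref{lem:induct} and Claim~\ref{clm:tile} again bound the size of the class.

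In total, $|\calL|<(2^{k_0}+D2^{k_0+\tau})\cdot2^{c\tau\kappa}\le2^k$.
\end{proof}

\section{Inner dispersers approaching capacity}

We now construct the inner dispersers required by Theorem~\ref{thm:ltg}.

\begin{definition}
A function on $b$-bit inputs is \emph{$(\eps,\rho)$-good} if it is a $(\log^5b,\eps)$-disperser with $\lceil\log^3b\rceil$ output bits and degree at most $\rho b$.
\end{definition}

\begin{theorem}\label{thm:inner}
Fix $\eps\in(0,1)$ and $\rho>1/\chi(\eps)$. For all sufficiently large $b$ there is an explicit $(\eps,\rho)$-good function on $b$ bits.
\end{theorem}

\paragraph{Folded Reed--Solomon codes.}
The next lemma is the list recovery bound of Guruswami and Rudra~\cite{GR08} in the error-free case. We repeat their argument because our input lists grow with the length.

\begin{lemma}\label{lem:frs}
Fix $\beta\in(0,1/2]$. For all sufficiently large $n$ and all integers $1\le\kappa\le n^{3/4}$, there is an explicit map $C:\B^n\to(\B^s)^N$ with $s=\Theta_\beta(\kappa\log n)$ and $Ns\le(1+3\beta)n$ that satisfies the following. For any $S_1,\dots,S_N\subseteq\B^s$ of size at most $2^\kappa$ each, fewer than $2^s$ inputs $x$ have $C(x)_u\in S_u$ for all $u$.
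\end{lemma}

\begin{proof}
Let $w=3\lceil\log n\rceil$ and $q=2^w$. Find a generator $g$ of $\F_q^*$ by exhaustive search. Set
\[
K=\Big\lceil\frac nw\Big\rceil,\quad
r=\Big\lceil\frac{\kappa+2}{\log(1+\beta)}\Big\rceil,\quad
a=\Big\lceil\frac r\beta\Big\rceil,\quad
N=\Big\lceil\frac{(1+\beta)K}{a}\Big\rceil,\quad
s=(a+r)w.
\]
Since $s=o(n)$, we have $Ns\le(1+\beta)^2Kw+s\le(1+3\beta)n$. In particular, the points $\alpha_{u,i}=g^{(u-1)(a+r)+i}$ for $u\in[N]$ and $0\le i<a+r$ are distinct. Read $x$ as a polynomial $f\in\F_q[X]$ of degree less than $K$, and let $C(x)_u=(f(\alpha_{u,i}))_{0\le i<a+r}$.

Put $R=Na$ and $h=r(r+1)$. We seek a nonzero polynomial $Q(X,Y_1,\dots,Y_r)$ of $(1,K,\dots,K)$-weighted degree less than $hR$ that vanishes with multiplicity $h$ at all points
\[
(\alpha_{u,i},v_i,\dots,v_{i+r-1}),\qquad u\in[N],\quad v\in S_u,\quad 0\le i<a.
\]
There are at most $2^\kappa R$ points. Each imposes $\binom{h+r}{r+1}\le\frac{(h+r)^{r+1}}{(r+1)!}<\frac{e\,h^{r+1}}{(r+1)!}$ linear conditions. The number of available monomials is at least the volume of the corresponding simplex, which is
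\[
\frac{(hR)^{r+1}}{(r+1)!\,K^r}~\ge~(1+\beta)^r\cdot\frac{R\,h^{r+1}}{(r+1)!}~\ge~4\cdot2^\kappa\cdot\frac{R\,h^{r+1}}{(r+1)!}.
\]
So $Q$ exists. If $C(x)_u\in S_u$ for all $u$, then $Q(X,f(X),f(gX),\dots,f(g^{r-1}X))$ has degree less than $hR$ and has $R$ distinct roots of multiplicity at least $h$. It is therefore identically zero.

The polynomial $H=X^{q-1}-g$ is irreducible over $\F_q$, and $f(gX)\equiv f(X)^q\pmod H$~\cite{GR08}. Divide $Q$ by the largest power of $H$ that divides it, which preserves the identity above. Reducing modulo $H$ gives a nonzero polynomial $\overline Q(Y_1,\dots,Y_r)$ over the field $\F_q[X]/(H)$. Its total degree is less than $hR/K=O_\beta(n^{3/2})$, which is less than $q$. Thus $\overline Q(Y,Y^q,\dots,Y^{q^{r-1}})$ is nonzero and has degree less than $q^r$. Every $f$ as above gives a root of it, and distinct $f$ give distinct roots because $K<q-1$. Finally, $q^r\le2^s$.
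\end{proof}

\begin{claim}\label{clm:concat}
Let $C$ be as in Lemma~\ref{lem:frs}, and let $\Gamma'$ be a $(\kappa,\eps)$-disperser on $s$ bits of degree $D'$. Then $\Gamma(x,(u,y))=\Gamma'(C(x)_u,y)$ is an $(s,\eps)$-disperser of degree $ND'$.
\end{claim}

\begin{proof}
Given an $\eps$-test $(T_{(u,y)})$, let $S_u$ be the list of $\Gamma'$ for the test $(T_{(u,y)})_y$. Then $|S_u|<2^\kappa$, and every $x$ in the list of $\Gamma$ has $C(x)_u\in S_u$ for all $u$.
\end{proof}

\paragraph{Reducing the length.}
Combining the outer code with Theorem~\ref{thm:ltg} shrinks the problem exponentially.

\begin{lemma}\label{lem:reduce}
Fix $0<\eta<\eps<1$, $\beta\in(0,1/2]$ and $\rho>0$. For all sufficiently large $b$ there is an integer $\tau=\Theta_\beta(\log^2b)$ such that any $(\eps-\eta,\rho)$-good function on $\tau$ bits yields an $(\eps,(1+4\beta)\rho)$-good function on $b$ bits. The latter can be evaluated in time $\mathrm{poly}(b)$ with one call to the former.
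\end{lemma}

\begin{proof}
Let $m=\lceil\log^3b\rceil$. Take $C$ from Lemma~\ref{lem:frs} with $n=b$ and $\kappa=2m$, so that $s=\Theta_\beta(\log^4b)$. Put $\tau=\lceil\sqrt s\rceil$.

Apply the prefix construction with $c=1$, $n_0=0$ and $W=\tau^2$, using the given function as $\Gamma_1$. Its output length $d=\lceil\log^3\tau\rceil$ is at least $A_\eta\log^2W$ for large $b$. So Lemma~\ref{lem:ext} supplies an extractor with $m$ output bits and $k_0=m+A_\eta\le W$. By Theorem~\ref{thm:ltg}, we get a $(k,\eps)$-disperser on $\tau^2\ge s$ bits of degree at most $\rho\tau^2$, where
\[
k~\le~m+A_\eta+\tau+\tau\log^5\tau+\log(\rho\tau^2+1)~=~m+o(\log^3b)~\le~2m.
\]
Claim~\ref{clm:concat} now gives an $(s,\eps)$-disperser on $b$ bits with $m$ output bits, and $s\le\log^5b$. Its degree is at most $N\rho\tau^2=(1+o(1))\rho Ns\le(1+4\beta)\rho b$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:inner}]
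Choose $\eta,\beta>0$ so small that $\eps-3\eta$ is a positive rational and $(1+4\beta)^3\rho_0\le\rho$, where $\rho_0=(1+\beta)/\chi(\eps-3\eta)$. After three applications of Lemma~\ref{lem:reduce}, it suffices to find an $(\eps-3\eta,\rho_0)$-good function on $b'=\Theta((\log\log\log b)^2)$ bits.

For large $b$, such a function exists by the second part of Claim~\ref{clm:capacity}, with $k=\lfloor\log^5b'\rfloor$ and $D=\lceil b'/\chi(\eps-3\eta)\rceil$. We find it by checking all functions against all tests. This takes time $2^{2^{O(b')}}=b^{o(1)}$.
\end{proof}

\section{The final dispersers}

\subsection{Constant density}

\begin{theorem}\label{thm:const}
Fix $\eps\in(0,1)$, $\gamma>0$ and an integer $c\ge1$. For all positive integers $n,k,m$ such that $\Delta=n-k$ is sufficiently large and $m\le k-\Delta^{1/(c+1)}\log^6\Delta$, there is an explicit $(k,\eps)$-disperser $\B^n\times[D]\to\B^m$ with $D\le(1+\gamma)c\Delta/\chi(\eps)$.
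\end{theorem}

\begin{proof}
Choose $\eta>0$ and $\rho$ with $1/\chi(\eps-\eta)<\rho<(1+\gamma)/\chi(\eps)$. Let $\Lambda=\lceil\Delta^{1/(c+1)}\log^6\Delta\rceil$. Since output bits can be dropped, we may assume $m=k-\Lambda$. Set
\[
\tau=\big\lceil(\Delta+\Lambda)^{1/(c+1)}\big\rceil,\qquad W=\tau^{c+1},\qquad n_0=\max(0,n-W),\qquad k_0=m+A_\eta.
\]
Then $\Delta+\Lambda\le W=(1+o(1))\Delta$, and so $n_0\le m\le k_0$. Pad the input with zeros to length $n_0+W\ge n$. For large $\Delta$ we have $k_0\le n\le n_0+W\le k_0+W$, and $d=\lceil\log^3\tau\rceil$ is at least $A_\eta\log^2W$. Hence Lemma~\ref{lem:ext} gives a $(k_0,\eta)$-extractor with seed length $d$ and $m$ output bits.

Let $\Gamma_j$ be the $(\eps-\eta,\rho)$-good function on $\tau^j$ bits from Theorem~\ref{thm:inner}, truncated to $d$ output bits. Since $\tau^c\le\Delta$, each $\Gamma_j$ is a $(\kappa,\eps-\eta)$-disperser with $\kappa=\log^5\Delta$. The prefix construction has degree
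\[
D~\le~c\rho W~\le~(1+\gamma)c\Delta/\chi(\eps).
\]
By Theorem~\ref{thm:ltg} it is a $(k',\eps)$-disperser, where
\[
k'~=~m+A_\eta+\tau+c\tau\log^5\Delta+\log(D+1)~=~m+o(\Lambda)~\le~k.\qedhere
\]
\end{proof}

One more use of the outer code extends the optimal degree to small entropies, with a shorter output.

\begin{corollary}\label{cor:low}
Fix $\eps\in(0,1)$ and $\gamma>0$. For all sufficiently large $n$ and $\log^3n\le k\le n^{2/3}$, there is an explicit $(k,\eps)$-disperser with $D\le(1+\gamma)(n-k)/\chi(\eps)$ and $m=\Omega(k/\log n)$.
\end{corollary}

\begin{proof}
Let $\beta>0$ be small. Apply Lemma~\ref{lem:frs} with $\kappa=\Theta_\beta(k/\log n)$ chosen so that $s\le k$. Since $\kappa=\Omega(k^{2/3})$, we have $\sqrt s\log^6s=o(\kappa)$. Also $s-\kappa\to\infty$. Theorem~\ref{thm:const} with $c=1$ therefore gives a $(\kappa,\eps)$-disperser on $s$ bits, with $\lfloor\kappa/2\rfloor$ output bits and degree at most $(1+\beta)s/\chi(\eps)$. Claim~\ref{clm:concat} turns it into a $(k,\eps)$-disperser on $n$ bits of degree at most $(1+\beta)(1+3\beta)n/\chi(\eps)$. This suffices because $k=o(n)$.
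\end{proof}

\subsection{Small density}

To let $\eps$ vary with $n$, we first raise the density to a small constant. The tool is the standard combination of an expander with pairwise independence (see \cite{Gol11}). We stop while hits are still rare, so that almost no samples are wasted.

\begin{claim}\label{clm:boost}
Let $\beta\in(0,1/2]$, $\eps\le\beta^2$ and $t=\lfloor\beta/\eps\rfloor$. There is an explicit $G:\B^{m'}\times[t]\to\B^m$ with $m'=m+O(\log(1/\eps))$ such that, for all sets $T_1,\dots,T_t$ of density at least $\eps$,
\[
\Pr_v\big[\,G(v,i)\in T_i\text{ for some }i\,\big]~\ge~\beta(1-\beta)^2.
\]
\end{claim}

\begin{proof}
We may assume $m$ is even, by adding an output bit and later dropping it. Take $\pi_w$ and $P$ from Theorem~\ref{thm:expander} with $\lambda=\eps$. The string $v$ encodes a uniform $a\in\B^m$ and, using $O(\log(1/\eps))$ further bits, pairwise independent uniform labels $w_1,\dots,w_t$. Let $G(v,i)=\pi_{w_i}(a)$.

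Let $f_i=\frac{\eps}{\mu(T_i)}\mathbf 1_{T_i}$ and $F_i=f_i(G(v,i))\in[0,1]$. Then $\E F_i=\eps$. For $i\ne j$ we have $\E[F_iF_j]=\langle Pf_i,Pf_j\rangle\le\eps^2+\lambda^2=2\eps^2$. The indicator of a hit is at least $1-\prod_i(1-F_i)\ge\sum_iF_i-\sum_{i<j}F_iF_j$. So a hit has probability at least $t\eps(1-t\eps)$. The claim follows from $\beta(1-\beta)\le t\eps\le\beta$.
\end{proof}

\begin{theorem}\label{thm:small-eps}
There is an absolute constant $A$ such that the following holds for every fixed $\gamma>0$ and integer $c\ge1$. Let $\eps\in(0,1/2]$, let $\Delta=n-k\ge\Delta_0(c,\gamma)$, and let
\[
1~\le~m~\le~k-\Delta^{1/(c+1)}\log^6\Delta-A\log(1/\eps).
\]
Then there is an explicit $(k,\eps)$-disperser $\B^n\times[D]\to\B^m$ with $D\le(1+\gamma)c\Delta/\chi(\eps)$.
\end{theorem}

\begin{proof}
Let $\beta>0$ be sufficiently small in terms of $\gamma$. We use the inequalities $\eps\le\chi(\eps)\ln2\le\eps/(1-\eps)$.

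If $\eps\ge\beta^2$, round $\eps$ down to a multiple $\eps_0$ of $\beta^3$. The derivative of $\chi$ on $[0,1/2]$ is at most $2/\ln2$, so $\chi(\eps_0)\ge(1-2\beta)\chi(\eps)$. There are finitely many values of $\eps_0$, and we apply Theorem~\ref{thm:const} to each, with $\beta$ in place of $\gamma$.

If $\eps<\beta^2$, take $G$ from Claim~\ref{clm:boost} and put $\eps_0=\beta(1-\beta)^2$. Theorem~\ref{thm:const} gives a $(k,\eps_0)$-disperser $\Gamma_0$ with $m'$ output bits and degree at most $(1+\beta)c\Delta/\chi(\eps_0)$. Define $\Gamma(x,(y,i))=G(\Gamma_0(x,y),i)$. Given an $\eps$-test $(T_{(y,i)})$, the sets
\[
T'_y~=~\{v\mid G(v,i)\in T_{(y,i)}\text{ for some }i\}
\]
form an $\eps_0$-test for $\Gamma_0$ with the same list. So $\Gamma$ is a $(k,\eps)$-disperser. Its degree is at most
\[
\frac\beta\eps\cdot\frac{(1+\beta)\,c\Delta\ln2}{\beta(1-\beta)^2}~\le~\frac{1+\beta}{(1-\beta)^3}\cdot\frac{c\Delta}{\chi(\eps)}.\qedhere
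\]
\end{proof}

\begin{thebibliography}{CWZZ26}
\small
\bibitem[AEL95]{AEL95} N.~Alon, J.~Edmonds, and M.~Luby. Linear time erasure codes with nearly optimal recovery. \emph{FOCS}, 1995.
\bibitem[AKS87]{AKS87} M.~Ajtai, J.~Koml\'os, and E.~Szemer\'edi. Deterministic simulation in LOGSPACE. \emph{STOC}, 1987.
\bibitem[CG88]{CG88} B.~Chor and O.~Goldreich. Unbiased bits from sources of weak randomness and probabilistic communication complexity. \emph{SIAM J.\ Comput.}, 1988.
\bibitem[CW89]{CW89} A.~Cohen and A.~Wigderson. Dispersers, deterministic amplification, and weak random sources. \emph{FOCS}, 1989.
\bibitem[CW26]{CW26} K.~Cheng and R.~Wu. Matrix samplers and quantum-proof extractors: their correspondence and almost-optimal constructions. arXiv:2610.37122, 2026.
\bibitem[CWZZ26]{CWZZ26} K.~Cheng, R.~Wu, Z.~Zhang, and J.~Zhu. Alphabet-efficient subspace design codes via dimension-free adaptive sampling. arXiv:2612.28872, 2026.
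\bibitem[GG81]{GG81} O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{JCSS}, 1981.
\bibitem[GGH26]{GGH26} R.~Goyal, V.~Guruswami, and J.-T.~Hsieh. Explicit constant-alphabet subspace design codes. arXiv:2604.15218, 2026.
\bibitem[GGR11]{GGR11} P.~Gopalan, V.~Guruswami, and P.~Raghavendra. List decoding tensor products and interleaved codes. \emph{SIAM J.\ Comput.}, 2011.
\bibitem[Gol11]{Gol11} O.~Goldreich. A sample of samplers: a computational perspective on sampling. In \emph{Studies in Complexity and Cryptography}, Springer, 2011.
\bibitem[GR08]{GR08} V.~Guruswami and A.~Rudra. Explicit codes achieving list decoding capacity: error-correction with optimal redundancy. \emph{IEEE Trans.\ Inf.\ Theory}, 2008.
\bibitem[GUV09]{GUV09} V.~Guruswami, C.~Umans, and S.~Vadhan. Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{J.\ ACM}, 2009.
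\bibitem[GW97]{GW97} O.~Goldreich and A.~Wigderson. Tiny families of functions with random properties: a quality-size trade-off for hashing. \emph{Random Struct.\ Algorithms}, 1997.
\bibitem[HLW06]{HLW06} S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bull.\ AMS}, 2006.
\bibitem[IZ89]{IZ89} R.~Impagliazzo and D.~Zuckerman. How to recycle random bits. \emph{FOCS}, 1989.
\bibitem[JMST25]{JMST25} F.~G.~Jeronimo, T.~Mittal, S.~Srivastava, and M.~Tulsiani. Explicit codes approaching generalized Singleton bound using expanders. \emph{STOC}, 2025.
\bibitem[NZ96]{NZ96} N.~Nisan and D.~Zuckerman. Randomness is linear in space. \emph{JCSS}, 1996.
\bibitem[RT00]{RT00} J.~Radhakrishnan and A.~Ta-Shma. Bounds for dispersers, extractors, and depth-two superconcentrators. \emph{SIAM J.\ Discrete Math.}, 2000.
\bibitem[RVW00]{RVW00} O.~Reingold, S.~Vadhan, and A.~Wigderson. Entropy waves, the zig-zag graph product, and new constant-degree expanders and extractors. \emph{FOCS}, 2000.
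\bibitem[Sha11]{Sha11} R.~Shaltiel. An introduction to randomness extractors. \emph{ICALP}, 2011.
\bibitem[Sip88]{Sip88} M.~Sipser. Expanders, randomness, or time versus space. \emph{JCSS}, 1988.
\bibitem[SSZ98]{SSZ98} M.~Saks, A.~Srinivasan, and S.~Zhou. Explicit OR-dispersers with polylogarithmic degree. \emph{J.\ ACM}, 1998.
\bibitem[SU05]{SU05} R.~Shaltiel and C.~Umans. Simple extractors for all min-entropies and a new pseudorandom generator. \emph{J.\ ACM}, 2005.
\bibitem[Ta02]{Ta02} A.~Ta-Shma. Almost optimal dispersers. \emph{Combinatorica}, 2002.
\bibitem[TUZ07]{TUZ07} A.~Ta-Shma, C.~Umans, and D.~Zuckerman. Lossless condensers, unbalanced expanders, and extractors. \emph{Combinatorica}, 2007.
\bibitem[TZS06]{TZS06} A.~Ta-Shma, D.~Zuckerman, and S.~Safra. Extractors from Reed--Muller codes. \emph{JCSS}, 2006.
\bibitem[XZ25]{XZ25} Z.~Xun and D.~Zuckerman. Near-optimal averaging samplers and matrix samplers. \emph{CCC}, 2025. arXiv:2411.10870.
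\bibitem[Zuc97]{Zuc97} D.~Zuckerman. Randomness-optimal oblivious sampling. \emph{Random Struct.\ Algorithms}, 1997.
\bibitem[Zuc07]{Zuc07} D.~Zuckerman. Linear degree extractors and the inapproximability of Max Clique and Chromatic Number. \emph{Theory of Computing}, 2007.
\end{thebibliography}

\appendix
\section{Auxiliary extractor claims}\label{app}

The argument below is adapted from \cite{GW97,RVW00}. It uses the following standard fact. Suppose $(U,V)$ has min-entropy at least $k_0$ and $U$ has $n_1$ bits. Then, with probability at least $1-\zeta$ over $U$, the conditional distribution of $V$ has min-entropy at least $k_0-n_1-\log(1/\zeta)$. Indeed, this holds for every value of $U$ whose probability is at least $\zeta2^{-n_1}$.

\begin{proof}[Proof of Lemma~\ref{lem:ext}]
Let $\zeta=\eta/5$, and let $B$ be a sufficiently large integer depending on $\eta$. If $n\le BW+2$, use Theorem~\ref{thm:guv} directly. Otherwise write $n=n_1+n_2$, with $n_1$ even and $n_2\in\{BW,BW+1\}$.

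Take the permutations $\pi_w$ of $\B^{n_1}$ from Theorem~\ref{thm:expander} with $\lambda=\zeta2^{-W/2}$, so that $d_0=O_\eta(W)$. Let $k_2=k_0-n_1-\lceil\log(1/\zeta)\rceil$, which is at least $(B-1)W-O_\eta(1)$. Theorem~\ref{thm:guv} gives a $(k_2,\zeta)$-extractor $E$ on $n_2$ bits, with seed length $O_\eta(\log^2W)$ and output length $k_2-O_\eta(1)\ge d_0$. Let $E'$ consist of its first $d_0$ output bits. For $a\in\B^{n_1}$ and $b\in\B^{n_2}$, define
\[
\Ext\big((a,b),(z_1,z_2)\big)~=~\big(a',\,E(b,z_2)\big),\qquad\text{where }a'=\pi_{E'(b,z_1)}(a).
\]
The output has $k_0-O_\eta(1)$ bits. For a suitable $A_\eta$ we can truncate it to $m$ bits, and the seed fits into $d$ bits. Any remaining seed bits are ignored.

Let $(a,b)$ have min-entropy at least $k_0$. By the fact above, $(a,E'(b,z_1))$ is $2\zeta$-close to $(a,w)$, where $w$ is uniform and independent of $a$. The density $f$ of $a$ relative to the uniform distribution is at most $2^{n-k_0}\le2^W$, so $\|f\|_2\le2^{W/2}$. The density of $\pi_w(a)$ is $Pf$, and $\|Pf-1\|_1\le\lambda\|f\|_2\le\zeta$. Hence $a'$ is $3\zeta$-close to uniform.

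For each fixed $z_1$, the map $(a,b)\mapsto(a',b)$ is a bijection, so $(a',b)$ has min-entropy at least $k_0$. By the same fact, $(a',E(b,z_2))$ is $2\zeta$-close to $a'$ followed by independent uniform bits. Averaging over $z_1$ and adding the errors, the output is $5\zeta=\eta$-close to uniform.
\end{proof}

\end{document}
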